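\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square]{natbib}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CLS}{\mathsf{CLS}}
\newcommand{\UEOPL}{\mathsf{UEOPL}}
\newcommand{\Line}{\textnormal{\textsc{Unique-EOPL}}}
\newcommand{\Sink}{\textnormal{\textsc{USO-Sink}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\rd}{round}
\DeclareMathOperator{\Fail}{Fail}
\DeclareMathOperator{\Miss}{Miss}

\title{The Hardness of Finding the Sink of a\\ Succinct Unique Sink Orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a subexponential-time, promise-preserving reduction from Unique End of Potential Line to finding the sink of a unique sink orientation described by a circuit. Hence the latter problem has no polynomial-time algorithm under a weak exponential-time hypothesis for $\UEOPL$, or under cryptographic assumptions that imply it.
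\end{abstract}

\section{Introduction}

Many natural problems in the class $\CLS$ are now known to be complete for it, from gradient descent \citep{FGHS} to Nash equilibria of network coordination games \citep{APY}. Problems whose solution is \emph{unique} are far less understood. A reduction to such a problem must leave exactly one solution in place, without knowing where that solution is.

A central example is the \emph{unique sink orientation} (USO), an orientation of the hypercube in which every face has exactly one sink \citep{SW}. Finding the global sink generalizes the P-matrix linear complementarity problem \citep{StW}, and through it simple stochastic games. It also generalizes linear programming \citep{GS}. In these applications the orientation comes with a short program that computes it. The natural computational problem therefore takes a Boolean circuit as input.

\citet{Kalai} asked where this problem lies among total search problems. \citet{FGMS} placed it in $\UEOPL$, a subclass of $\CLS$ that they introduced to capture uniqueness. They also proved $\UEOPL$-completeness for a relaxation in which only certain faces need a unique sink, namely those obtained by fixing coordinates in one prescribed order. Hardness of USO itself was left open, and they identified the requirement on \emph{all} faces as the missing step. To our knowledge, no complexity-theoretic or cryptographic assumption was known to rule out a polynomial-time algorithm.

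\subsection{Our results}

We study the following total version of the problem. The \emph{outmap} $o(u)$ indicates which edges leave the vertex $u$.

\medskip
\noindent\Sink
\begin{itemize}
\item \emph{Input:} A circuit $o:\{0,1\}^N\to\{0,1\}^N$.
\item \emph{Output:} A \emph{sink}, that is, a vertex $u$ with $o(u)=0^N$; or a \emph{clash}, that is, vertices $u\ne v$ with $(u\oplus v)\wedge(o(u)\oplus o(v))=0^N$.
\end{itemize}

The circuit describes a USO exactly when it has no clash. We reduce from \Line, the defining problem of $\UEOPL$ (Section~\ref{sec:ueopl}). An instance with $\ell$-bit potentials can be solved by following a path for at most $2^\ell$ steps. Our first result embeds this path in a much smaller instance of \Sink.

\begin{maintheorem}\label{thm:main}
Given a \Line{} instance of size $s$ with $\ell$-bit potentials, one can construct an instance of \Sink{} in deterministic time
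\[
\poly(s)\cdot 2^{O(\sqrt{\ell\log s})}.
\]
Every sink or clash can be decoded into a solution of the source within the same time. If the source has no violations, the constructed circuit describes a USO.
\end{maintheorem}

\citet{BFHS} recently proposed the \emph{weak exponential-time hypothesis} (weak ETH) for $\UEOPL$. It states that, for some constant $c$, the instances with $s\le\ell^c$ cannot be solved in time $2^{O(\ell^{1-\delta})}$ for any $\delta>0$. Our second result is a quasi-polynomial lower bound under this hypothesis.

\begin{maintheorem}\label{thm:hard}
Under the weak ETH for $\UEOPL$, no algorithm solves \Sink{} on circuits of size $M$ in time $M^{O((\log M)^{1-\delta})}$, for any $0<\delta\le1$. If the hypothesis holds for violation-free instances, the bound holds even when the circuit is promised to describe a USO.
\end{maintheorem}

\citet{BFHS} derive the weak ETH from the repeated-squaring and strong Fiat--Shamir assumptions of \citet{EFKP}, with suitable parameters. Those assumptions therefore also rule out a polynomial-time algorithm for \Sink.

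Our reduction is not polynomial, so it does not establish $\UEOPL$-completeness. We also do not claim that our orientations are acyclic or that they arise from P-matrices.

\subsection{Technical overview}

The source is a sequence of labels $x_0,x_1,\ldots$. We can test a guess for $x_t$, and we can compute $x_{t+1}$ from $x_t$. We want a USO whose sink reveals a distant label.

A natural plan is to cut the sequence into $q$ segments and embed each one recursively. When the last label $y$ of a segment is reached, we record it in a few coordinates and reuse the others for the next segment. This fails on a face that freezes the working coordinates and leaves the recording coordinates free. Such a face can have one sink where the first segment is stuck and another where $y$ is recorded. To avoid this, the orientation must steer some unfinished vertices toward the record of $y$. But a circuit does not know $y$. Unlike an oracle, it can use only the labels that it can extract from the vertex at hand.

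\paragraph{Basic idea.}
We use the two-way decoding argument of \citet{APY}. They represent each bit of a discrete instance by a block of variables. If the control value of some block is fractional, that block yields a solution directly. Otherwise the blocks spell out a solution of the discrete instance, and a second decoder applies.

We apply this dichotomy at \emph{every vertex}, in order to evaluate the orientation. Each bit of the recursively built USO becomes a \emph{pool} of bits, subject to tests that depend on $y$. A fractional pool that passes a test reveals $y$ directly. If there is no such pool, the pools round to a vertex of the smaller USO. Then either $y$ can be decoded from that vertex, or the outmap does not depend on $y$. So we may use $y$ freely when defining the orientation.

\paragraph{Planting a basin.}
We create a region, the \emph{basin}, in which all edges point toward an encoding of $y$. A vertex lies in the basin if some block of pools has few failed tests. The partition into blocks also encodes $y$. A vertex of large outdegree normally fails many tests in every block, and if it does not, list decoding recovers $y$. Each pool is rounded using only its own bits. One evaluation of the smaller USO therefore suffices, even at a vertex that reveals $y$ but none of the intermediate labels.

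\paragraph{Reusing the coordinates.}
Inside the basin we keep the blocks up to the first one with few failures, and we pass all other coordinates to the next segment. Keeping many blocks forces many outgoing edges. A vertex of small outdegree therefore gets through all $q$ segments. One level of recursion multiplies the length by $q$, while the dimension grows by a factor independent of $q$.

\subsection{Further related work}

Most work on USOs counts queries to the outmap. In that model, \citet{SW} gave exponential algorithms, \citet{HZ} gave a bound of $e^{\sqrt{(2+o(1))N}}$ for acyclic USOs, and \citet{SS} proved a deterministic lower bound of $\Omega(N^2/\log N)$. Query lower bounds do not constrain algorithms that inspect a circuit. For circuits, \citet{GT} showed that \emph{recognizing} a USO is $\mathsf{coNP}$-complete. \citet{GGH} proved cryptographic hardness of computing a unique Nash equilibrium, a problem to which USO reduces.

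The closest result is the subexponential reduction of \citet{BFHS} from \Line{} to Tarski fixed points, and our theorems are modeled on theirs. They also split a line recursively into many segments, extending the halving construction of \citet{FGMS}. Related pebbling arguments appear in \citet{BPR} and \citet{HY}. Two-way decoding was used before \citet{APY} by \citet{FGHS} and \citet{BC}.

\section{Preliminaries}

\paragraph{Notation.}
Let $[n]=\{1,\ldots,n\}$. For a bit string $w$, we write $w|_D$ for its restriction to the coordinates in $D$. We set $\maj(w)=1$ if more than half of its bits are $1$, and $\maj(w)=0$ otherwise. Labels have $\lambda\ge2$ bits.

\subsection{Unique sink orientations}

We describe an orientation by its \emph{target map} $a(u)=u\oplus o(u)$. The edge in direction $i$ leaves $u$ exactly when $u_i\ne a(u)_i$. A coordinate $i$ \emph{separates} $u$ and $v$ if $u_i\ne v_i$ and $a(u)_i=a(v)_i$. A clash is thus a pair of distinct vertices that no coordinate separates.

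\begin{lemma}[\citealp{SW}]\label{lem:sw}
A map $a:\{0,1\}^n\to\{0,1\}^n$ is the target map of a USO if and only if every two distinct vertices are separated by some coordinate.
\end{lemma}

We identify a USO with its target map. By the lemma, a constant map is a USO, and adding coordinates with target $0$ to a USO gives a USO. The following replacement rule is due to \citet{SS}. We include its short proof.

\begin{lemma}\label{lem:replace}
Let $a$ be a USO, and let $G$ be a face with set of fixed coordinates $C$. Suppose that $a(u)|_C$ is the same for all $u\in G$. Replacing the orientation inside $G$ by any USO of $G$ yields a USO.
\end{lemma}

\begin{proof}
Only pairs $u\in G$, $v\notin G$ need checking. Let $u'\in G$ agree with $v$ outside $C$. In the original map some coordinate $i$ separates $u'$ and $v$, and necessarily $i\in C$. On $C$, the vertices $u$ and $u'$ have the same bits and targets, and these targets are unchanged. So $i$ separates $u$ and $v$.
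\end{proof}

\subsection{Unique end of potential line}\label{sec:ueopl}

\begin{definition}[\citealp{FGMS}]
An instance of \Line{} consists of circuits $S,P:\{0,1\}^\lambda\to\{0,1\}^\lambda$ and $V:\{0,1\}^\lambda\to\{0,\ldots,2^\ell-1\}$, with $P(0^\lambda)=0^\lambda\ne S(0^\lambda)$ and $V(0^\lambda)=0$. A solution is one of the following.
\begin{itemize}
\item[(U)] A label $x$ with $P(S(x))\ne x$.
\item[(V1)] A label $x$ with $S(x)\ne x$, $P(S(x))=x$ and $V(S(x))\le V(x)$.
\item[(V2)] A label $x\ne0^\lambda$ with $S(P(x))\ne x$.
\item[(V3)] Labels $x\ne y$ with $S(x)\ne x$ and $S(y)\ne y$, such that $V(x)=V(y)$ or $V(x)<V(y)<V(S(x))$.
\end{itemize}
The last three types are called \emph{violations}.
\end{definition}

Until Section~\ref{sec:violations} we use a simpler object. A \emph{line} is an arbitrary sequence $(x_t)_{t\ge0}$ of labels. Its oracle answers a query $(t,x)$ with $x_{t+1}$ if $x=x_t$, and with $\bot$ otherwise. In particular, the oracle can pick out $x_t$ from any list that contains it.

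\section{Partitions that encode a label}\label{sec:partitions}

We assign a partition to each label so that any large set meets every block, except for a short list of labels that can be found efficiently. This is a standard use of concatenated codes as samplers (see \citealp{TZ}). We rely on the following algorithm.

\begin{lemma}[\citealp{Sudan}]\label{lem:sudan}
Given a finite field $\mathbb F$ and a set $\Gamma\subseteq\mathbb F^2$, one can list, in deterministic time $\poly(|\mathbb F|,\lambda)$, all polynomials of degree less than $\lambda$ whose graph contains more than $2\sqrt{\lambda|\Gamma|}$ points of $\Gamma$.
\end{lemma}

Let $q\ge2$ be a power of two and let $0<\epsilon\le1$. Call $n$ \emph{$(q,\epsilon)$-admissible} if it is a positive multiple of $qf^2$ for some power of two $f\ge256\lambda q/\epsilon^4$.

\begin{lemma}\label{lem:partition}
Let $n$ be $(q,\epsilon)$-admissible. To each label $y$ one can assign a partition $B^y_1,\ldots,B^y_q$ of $[n]$ into blocks of size $n/q$, computable in time $\poly(n)$, with the following property. Given $X\subseteq[n]$ with $|X|\ge\epsilon n$, one can compute in time $\poly(n)$ a list containing every $y$ such that
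\[
|X\cap B^y_j|<\frac{\epsilon n}{2q}\quad\text{for some }j.
\]
\end{lemma}

\begin{proof}
Let $\mathbb F$ be the field with $f$ elements, let $\Sigma=\mathbb F_2^{\log_2q}$, and fix a surjective $\mathbb F_2$-linear map $\pi:\mathbb F\to\Sigma$. Identify $[q]$ with $\Sigma$, and $[n]$ with $\mathbb F\times\mathbb F\times\Sigma\times[n/(qf^2)]$. Let $h_y$ be the polynomial of degree less than $\lambda$ whose coefficients are the bits of $y$. Define
\[
B^y_j=\{(\alpha,\gamma,v,k): v=j+\pi(\gamma\,h_y(\alpha))\}.
\]

Let $\mu(\alpha,\gamma,v)$ be the fraction of indices $k$ with $(\alpha,\gamma,v,k)\in X$, and let $\mu_\alpha$ be its average over $\gamma$ and $v$. Put
\[
g(\alpha,\sigma,j)=\frac1f\sum_{\gamma\in\mathbb F}\mu\bigl(\alpha,\gamma,j+\pi(\gamma\sigma)\bigr).
\]
For uniform $(\sigma,j)\in\mathbb F\times\Sigma$, the values $j+\pi(\gamma\sigma)$ are uniform and pairwise independent. Hence, for fixed $\alpha$, the variable $g(\alpha,\sigma,j)$ has mean $\mu_\alpha$ and variance at most $1/(4f)$. By Chebyshev's inequality, at most $4q/\epsilon^2$ pairs $(\sigma,j)$ satisfy $g(\alpha,\sigma,j)\le\mu_\alpha-\epsilon/4$. Let $\Gamma$ be the set of pairs $(\alpha,\sigma)$ for which this holds for some $j$. Then $|\Gamma|\le4qf/\epsilon^2$.

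Suppose that $X$ has density less than $\epsilon/2$ in $B^y_j$. Then the average over $\alpha$ of $\mu_\alpha-g(\alpha,h_y(\alpha),j)$ exceeds $\epsilon/2$. Each term is at most $1$, so more than $\epsilon f/4$ terms are at least $\epsilon/4$. Thus the graph of $h_y$ contains more than $\epsilon f/4$ points of $\Gamma$. The choice of $f$ gives $\epsilon f/4\ge2\sqrt{\lambda|\Gamma|}$, so Lemma~\ref{lem:sudan} lists $h_y$.
\end{proof}

\section{The main reduction}\label{sec:reduction}

For the recursion, we need every vertex of small outdegree to reveal the last label, and not only the sink.

\begin{definition}
An \emph{$(n,\epsilon,T)$-embedding} is a deterministic oracle algorithm $E$ such that, for every line and every $t\ge0$:
\begin{enumerate}
\item on input $(t,x_t,u)$ with $u\in\{0,1\}^n$, it outputs a string $a_t(u)$, and the map $a_t$ is a USO;
\item if $u$ has outdegree less than $\epsilon n$ in $a_t$, it also outputs $x_{t+T}$.
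\end{enumerate}
In this section, an oracle query or an operation on a time index counts as one step.
\end{definition}

Fix such an embedding $E$, with $n$ being $(q,\epsilon)$-admissible. Until Section~\ref{sec:together}, also fix a line and a time $t$, and write $a=a_t$ and $y=x_{t+T}$.

\subsection{Basin construction}\label{sec:basin}

\paragraph{Pools.}
Let $R=O(\lambda^2)$ be the least $(4,1/4)$-admissible integer. Lemma~\ref{lem:partition} assigns to $y$ a partition of $[R]$ into four equal blocks. Call the first two $A^0$ and $A^1$, and let $D$ be the union of the other two. Let $c\in\{0,1\}^R$ be the indicator of $A^1$, so that $c$ equals $\beta$ on $A^\beta$ for $\beta\in\{0,1\}$.

A \emph{pool} is a string $w\in\{0,1\}^R$. It \emph{passes test $\beta$} if it equals $\beta$ everywhere on $A^\beta$. Define
\[
\rd(w)=\begin{cases}
\maj(w|_D)&\text{if $w$ passes at least one test},\\
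\maj(w)&\text{otherwise}.
\end{cases}
\]

\paragraph{Light sets.}
Let $B_1,\ldots,B_q$ be the partition of $[n]$ that Lemma~\ref{lem:partition} assigns to $y$, and put $\theta=\epsilon n/(2q)$. A set $X\subseteq[n]$ is \emph{light} if $|X\cap B_j|<\theta$ for some $j$, and \emph{heavy} otherwise. Subsets of light sets are light. The set $[n]$ is heavy, and every heavy set has at least $q\theta=\epsilon n/2$ elements.

\paragraph{The orientation.}
For a vertex $u=(u_1,\ldots,u_n)$ consisting of $n$ pools, define
\begin{align*}
z(u)&=(\rd(u_1),\ldots,\rd(u_n)),\\
b(u)&=a(z(u)),\\
\Fail(u)&=\{p: u_p\text{ does not pass test }b(u)_p\},\\
\Miss(u)&=\{p: u_p\text{ does not pass both tests}\}.
\end{align*}
Note that $\Fail(u)\subseteq\Miss(u)$. The \emph{basin} consists of the vertices $u$ for which $\Miss(u)$ is light. The target $\widehat a(u)_p$ of pool $p$ is given by the first rule that applies.
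\begin{itemize}
\item[(R1)] If $u$ is in the basin, the target is $c$.
\item[(R2)] If $\Fail(u)$ is light and $p\notin\Fail(u)$, the target equals $c$ on $A^0\cup A^1$ and equals $b(u)_p$ on $D$.
\item[(R3)] Otherwise, the target equals $b(u)_p$ in all $R$ coordinates.
\end{itemize}

\begin{lemma}\label{lem:plant}
The map $\widehat a$ is a USO.
\end{lemma}

\begin{proof}
Suppose that no coordinate separates $u$ and $v$, so that $u$ and $v$ agree wherever their targets agree. By Lemma~\ref{lem:sw} it suffices to show $u=v$. There are three cases.
\begin{itemize}
\item \emph{Both vertices are in the basin.} Their targets agree everywhere, so $u=v$.

\item \emph{Exactly one, say $u$, is in the basin.} Let $p\in\Fail(v)$ and $\beta=b(v)_p$. Both targets of pool $p$ equal $\beta$ on $A^\beta$. Hence $u_p$ and $v_p$ agree there, and $u_p$ does not pass test $\beta$. Thus $\Fail(v)\subseteq\Miss(u)$, and $\Fail(v)$ is light.

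Rule (R2) now applies at $v$ to every $p\notin\Fail(v)$. For such $p$, the pools $u_p$ and $v_p$ agree on $A^0\cup A^1$, so they pass the same tests. It follows that $\Miss(v)\subseteq\Miss(u)$. This puts $v$ in the basin, a contradiction.

\item \emph{Neither is in the basin.} Consider any $p$ with $b(u)_p=b(v)_p=\beta$. Under both (R2) and (R3), the target equals $\beta$ on $A^\beta\cup D$. Hence $u_p$ and $v_p$ agree there, and either both pass test $\beta$ or neither does. If both pass, they are rounded by the same majority on $D$. If neither passes, (R3) applies to both and $u_p=v_p$. Either way, $z(u)_p=z(v)_p$.

So no coordinate separates $z(u)$ and $z(v)$ in $a$, which gives $z(u)=z(v)$ and $b(u)=b(v)$. The preceding argument then applies to every $p$ and shows $\Fail(u)=\Fail(v)$. Therefore $\widehat a(u)=\widehat a(v)$, and $u=v$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:out}
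If $u$ is in the basin, every pool in $\Miss(u)$ contains an outgoing direction. If $u$ is outside the basin, its outdegree is at least $\epsilon n/2$.
\end{lemma}

\begin{proof}
A pool in $\Miss(u)$ differs from $c$ somewhere on $A^0\cup A^1$, which proves the first claim. Let $u$ be outside the basin. Each pool in $\Fail(u)$ differs from its target under (R3), so we are done if $\Fail(u)$ is heavy. Otherwise (R2) applies to the other pools, and every pool in the heavy set $\Miss(u)$ differs from its target.
\end{proof}

The definition of $\widehat a$ uses $y$ throughout. We next show how to evaluate it from $(t,x_t,u)$ alone.

\subsection{Fractional case}

Call a pool \emph{fractional} if the average of its bits lies in $[1/4,3/4]$, and \emph{Boolean} otherwise. In the fractional case, some fractional pool of $u$ passes a test.

\begin{lemma}\label{lem:fractional}
Given $u$, one can compute in time $\poly(nR)$ a list of labels that contains $y$ whenever $u$ is in the fractional case. Every vertex of the basin is in the fractional case.
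\end{lemma}

\begin{proof}
For each fractional pool $w$ and each $\beta\in\{0,1\}$, the set $\{i:w_i\ne\beta\}$ has size at least $R/4$. Apply Lemma~\ref{lem:partition} to each of these sets, and combine the lists. If $w$ passes test $\beta$, the set is disjoint from the block $A^\beta$, so $y$ is listed.

If $u$ is in the basin, then $\Miss(u)\ne[n]$, so some pool passes both tests. That pool has at least $R/4$ zeros and at least $R/4$ ones, and is therefore fractional.
\end{proof}

\subsection{Boolean case}

In the Boolean case, every pool that passes a test is Boolean. Here we can find $z(u)$ without knowing $y$ and turn to the decoder of the smaller USO.

\begin{lemma}\label{lem:boolean}
If $u$ is in the Boolean case, then $\widehat a(u)$ can be computed from $(t,x_t,u)$ with one call to $E$ and $\poly(nR)$ further steps.
\end{lemma}

\begin{proof}
Suppose that $u_p$ passes test $\beta$. At least $R/4$ of its bits equal $\beta$. Since it is Boolean, fewer than $R/4=|D|/2$ of its bits differ from $\beta$. Hence
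\begin{equation}\label{eq:pass}
u_p\text{ passes test }\beta\quad\Longrightarrow\quad\rd(u_p)=\maj(u_p)=\beta.
\end{equation}
A pool that passes no test is rounded by majority by definition. So $z(u)=(\maj(u_p))_{p\in[n]}$, and one call to $E$ gives $b(u)$.

Let $X=\{p:z(u)_p\ne b(u)_p\}$ be the set of outgoing directions of $z(u)$. By \eqref{eq:pass}, $X\subseteq\Fail(u)$. If $|X|<\epsilon n$, the call to $E$ also returned $y$. Otherwise, apply Lemma~\ref{lem:partition} to $X$ and check the listed labels with the oracle. If either route produces $y$, we evaluate the three rules directly.

If neither does, then $|X|\ge\epsilon n$ and $y$ was not listed, so $X$ is heavy. Then $\Fail(u)$ and $\Miss(u)$ are heavy as well. Rule (R3) applies to every pool, and it needs only $b(u)$.
\end{proof}

\subsection{Putting everything together}\label{sec:together}

We first combine the two cases.

\begin{lemma}\label{lem:eval}
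Given $(t,x_t,u)$, one can compute $\widehat a(u)$ and decide whether $u$ is in the basin, with at most one call to $E$ and $\poly(nR)$ further steps. If $u$ is in the basin, the procedure finds $y$ and does not call $E$.
\end{lemma}

\begin{proof}
Check the list of Lemma~\ref{lem:fractional} with the oracle. If it does not contain $y$, then $u$ is in the Boolean case and outside the basin, and Lemma~\ref{lem:boolean} applies. If it contains $y$, compute $\Miss(u)$. For $u$ in the basin, apply (R1). For $u$ outside it, compute $z(u)$, call $E$ to obtain $b(u)$, and apply (R2) and (R3).
\end{proof}

Next we run $q$ consecutive segments on shared coordinates.

\begin{lemma}\label{lem:step}
There is a $(3Rn,\ \epsilon/(6R),\ qT)$-embedding that makes at most one call to $E$ and takes $\poly(nR)$ further steps.
\end{lemma}

\begin{proof}
Fix a line and a starting time $t$, and let $N=3Rn$.

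\paragraph{The orientation.}
For $i=q,q-1,\ldots,0$ and every $J\subseteq[N]$, we define a USO $a^{i,J}$ on $\{0,1\}^J$, which we call \emph{stage $i$}. If $i=q$ or $|J|<Rn$, all targets are $0$.

Otherwise, arrange the first $Rn$ coordinates of $J$ into $n$ pools. Give them the targets $\widehat a$ of Section~\ref{sec:basin} for the segment from $t+iT$ to $t+(i+1)T$, and give the other coordinates target $0$. By Lemma~\ref{lem:plant} this is a USO. Its target is constant on the basin.

For $u$ in the basin, let $j(u)$ be the least $j$ with $|\Miss(u)\cap B_j|<\theta$. Let $C(u)$ consist of all coordinates of the pools in $B_1\cup\cdots\cup B_{j(u)}$. Any vertex that agrees with $u$ on $C(u)$ is also in the basin, with the same $j$ and the same $C$. Therefore the faces
\[
G(u)=\{v\in\{0,1\}^J: v|_{C(u)}=u|_{C(u)}\}
\]
partition the basin. Replace the orientation inside each face $G(u)$ by $a^{i+1,J\setminus C(u)}$. The faces are disjoint, so Lemma~\ref{lem:replace} applies to them one after another. The result is the USO $a^{i,J}$. The new embedding uses $a^{0,[N]}$.

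\paragraph{Evaluation.}
We follow a vertex $u$ through the stages, entering stage $i$ with the label $x_{t+iT}$ and the current set $J$. If $i=q$ or $|J|<Rn$, we output $0$ on $J$ and stop. Otherwise we apply Lemma~\ref{lem:eval}. If $u|_J$ is outside the basin, this gives all remaining targets, and we stop.

If $u|_J$ is in the basin, we say that the stage \emph{accepts}. We then know $x_{t+(i+1)T}$ and can compute $C=C(u|_J)$. We output the targets of rule (R1) on $C$ and continue with $J\setminus C$. Accepting stages do not call $E$, so there is at most one call in total.

\paragraph{Vertices of small outdegree.}
Suppose that $u$ has outdegree less than $\frac{\epsilon}{6R}N=\epsilon n/2=q\theta$. Consider an accepting stage with index $j=j(u|_J)$. Each of its first $j-1$ blocks contains at least $\theta$ pools of $\Miss(u|_J)$. By Lemma~\ref{lem:out}, its set $C$ contains at least $(j-1)\theta$ outgoing directions.

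The sets $C$ of different stages are disjoint. Summing over the accepting stages gives $\sum(j-1)<q$, and hence $\sum j<2q$. Each block occupies $Rn/q$ coordinates, so fewer than $2Rn$ coordinates are ever removed. Thus $|J|>Rn$ throughout.

By Lemma~\ref{lem:out}, a stage $i<q$ that did not accept would contribute at least $\epsilon n/2$ outgoing directions. So all $q$ stages accept, and the last one yields $x_{t+qT}$.
\end{proof}

\begin{theorem}\label{thm:embedding}
For every power of two $q\ge2$ and every integer $d\ge1$, there is an $(N,\epsilon,q^d)$-embedding with $\epsilon>0$ and $N\le q^3\lambda^{O(d)}$. It is uniform in $\lambda,q,d$ and takes $\poly(N)$ steps.
\end{theorem}

\begin{proof}
Let $f$ be the least power of two with $f\ge256\lambda q(6R)^{4d}$. For $0\le k\le d$, put
\[
n_k=qf^2(3R)^k\qquad\text{and}\qquad\epsilon_k=(6R)^{-k}.
\]
Each $n_k$ is $(q,\epsilon_k)$-admissible. We obtain an $(n_0,1,1)$-embedding by using the target $0$ everywhere and getting $x_{t+1}$ from the oracle. Applying Lemma~\ref{lem:step} $d$ times gives an $(n_d,\epsilon_d,q^d)$-embedding. Since $R=O(\lambda^2)$, we have $N=n_d\le q^3\lambda^{O(d)}$. Each level makes at most one recursive call, so the number of steps is $d\cdot\poly(N)=\poly(N)$.
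\end{proof}

\section{Lines with violations}\label{sec:violations}

An instance of \Line{} need not describe a single line, so the circuit built from it may have clashes. We show that these can be decoded too. The following statement refines Main Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:param}
For every integer $d\ge1$, there is a reduction from \Line{} to \Sink{} whose instance map and decoder run in time $\poly(s)\cdot2^{O(\ell/d)}\lambda^{O(d)}$, with constants independent of $d$. It maps violation-free instances to USOs.
\end{theorem}

\begin{proof}
Call a label \emph{terminal} if it is a solution of type (U) or (V1). Call $x$ \emph{regular} if it is not terminal and $S(x)\ne x$. The label $0^\lambda$ is regular or terminal. If $x$ is regular, then $P(S(x))=x$ and $V(S(x))>V(x)$. Its successor $x'=S(x)$ is again regular or terminal, because $S(x')=x'$ would give $P(S(x'))=x\ne x'$.

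\paragraph{The oracle.}
A regular label $x$ is \emph{valid at time $t$} if $V(x)\le t<V(S(x))$. A terminal label $x$ is valid at time $t$ if $V(x)\le t$. No other label is valid. Define
\[
\mathcal O(t,x)=\begin{cases}
\bot&\text{if $x$ is not valid at time $t$},\\
x&\text{if $x$ is valid at times $t$ and $t+1$},\\
S(x)&\text{otherwise}.
\end{cases}
\]
In the last case, $x$ is regular and $V(S(x))=t+1$. So every answer other than $\bot$ is valid at time $t+1$. Since $0^\lambda$ is valid at time $0$, every time has a valid label. A label valid at a time $t\ge2^\ell$ is terminal.

A \emph{collision} is a pair of distinct labels that are valid at the same time. Every collision yields a solution: either one of the labels is terminal, or both are regular and they form a violation of type (V3).

A violation-free instance has no collision. To see this, let $x\ne0^\lambda$ be regular or terminal, and let $w=P(x)$. Then $S(w)=x$, as there is no violation (V2). Also $w\ne x$, since a label fixed by both $S$ and $P$ is neither regular nor terminal. Since $P(S(w))=w$ and there is no violation (V1), the label $w$ is regular and $V(w)<V(x)$. By induction, $x$ is reached from $0^\lambda$ by following $S$ through regular labels. The labels on this path have disjoint intervals of validity. Hence, for a violation-free instance, $\mathcal O$ is the oracle of a line.

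\paragraph{The instance.}
Let $q=2^{\lceil\ell/d\rceil}$ and $L=q^d\ge2^\ell$, and let $E$ be the embedding of Theorem~\ref{thm:embedding}. On input $u$, our circuit runs $E$ on $(0,0^\lambda,u)$ with oracle $\mathcal O$, for at most the number of steps guaranteed by that theorem. It outputs the exclusive or of $u$ and the returned target, taking the target to be $0^N$ if none is returned. Time indices have $O(\ell+d)$ bits, so the circuit can be built within the stated time. If the source is violation-free, the circuit describes a USO.

\paragraph{The decoder.}
Given a sink or a clash, repeat the runs of $E$ on its one or two vertices. Record the pair $(0,0^\lambda)$. For every query $(t,x)$ with an answer $x'\ne\bot$, record $(t,x)$ and $(t+1,x')$. Each recorded label is valid at its recorded time. If the records contain a collision, we obtain a solution of the source.

Otherwise, define a line $(\widetilde x_t)$ for the purpose of analysis. Let $\widetilde x_t$ be the label recorded at time $t$ if there is one, and any label valid at time $t$ if there is none. The oracle of this line agrees with $\mathcal O$ on every query made in the runs. Indeed, answers other than $\bot$ are reproduced by the records. An answer $\bot$ was given only to an invalid label, which differs from $\widetilde x_t$.

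The runs are therefore also runs of $E$ on the line $(\widetilde x_t)$, for which $E$ computes a USO. By Lemma~\ref{lem:sw}, the given solution is not a clash. It is thus a sink, and $E$ outputs $\widetilde x_L$ on it. This label is valid at time $L\ge2^\ell$, so it is terminal and solves the source.
\end{proof}

\begin{proof}[Proof of Main Theorems~\ref{thm:main} and~\ref{thm:hard}]
Take $d=\lceil\sqrt{\ell/\log s}\,\rceil$ in Theorem~\ref{thm:param}. Since $\lambda\le s$, this gives Main Theorem~\ref{thm:main}.

When $s\le\ell^c$, the reduction takes time $2^{O(\sqrt{\ell\log\ell})}$, which also bounds the size $M$ of its output. An algorithm for \Sink{} with running time $M^{O((\log M)^{1-\delta})}$ would then solve the source in time
\[
2^{O((\ell\log\ell)^{1-\delta/2})}\le2^{O(\ell^{1-\delta/4})},
\]
contradicting the hypothesis. On violation-free sources the algorithm is run only on USOs, which proves the statement about the promise problem.
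\end{proof}

\section{Conclusion}

We proved that finding the sink of a succinct USO takes superpolynomial time under the weak ETH for $\UEOPL$. Two-way decoding allowed us to define the orientation using labels that the circuit does not know, since every vertex whose outmap needs a label also reveals it. It remains open whether the reduction can be made polynomial, and whether the same hardness holds for succinct acyclic USOs or for the P-matrix linear complementarity problem.

\end{document}
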